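\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[noend]{algpseudocode}
\usepackage{algorithm}
\usepackage{microtype}
\usepackage{paralist}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{A Strongly Polynomial Algorithm for Generalized Flow\\ Maximization in $\tilde O(mn)$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic strongly polynomial algorithm that solves the uncapacitated maximum generalized flow problem on $n$ nodes and $m$ arcs in $O(n(m+n\log n)\log^3 n)$ arithmetic operations. The best previous bound, due to Olver and V\'egh, is larger by almost a factor $m$. The new bound is within a factor $O(\log^2 n)$ of Orlin's bound for uncapacitated minimum cost flow, which reduces to this problem. The main idea is to ignore the gain factors in the flow conservation constraints for as long as the dual variables move by at most a constant factor. The resulting error is only a constant fraction of the amount of flow rerouted, regardless of how much flow the network already carries.
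\end{abstract}

\section{Introduction}
A generalized flow network is a directed graph in which every arc $e$ has a gain factor $\gamma_e>0$: one unit entering $e$ leaves it as $\gamma_e$ units. The maximum generalized flow problem asks to deliver as much as possible to a sink $t$, subject to node demands or arc capacities. The model goes back to Kantorovich~\cite{kantorovich}. It describes leakage in transport, currency exchange, and the conversion of materials; see \cite[Chapter 15]{amo}.

Goldberg, Plotkin, and Tardos~\cite{GPT} found the first combinatorial polynomial time algorithms. Later improvements include those of Goldfarb, Jin, and Orlin~\cite{GJO} and of Radzik~\cite{Radzik}. The latter solves the capacitated problem in $O(mn(m+n\log n)\log B)$ time, where $B$ is the largest integer in the input. Interior point methods are faster if an additive error $\delta$ is allowed. Following Daitch and Spielman~\cite{DS}, Jiang, Kapralov, Li, and Sidford~\cite{JKLS} reached a randomized running time of $\tilde O((m+n^{1.5})\operatorname{polylog}(U/\delta))$, where $U$ bounds the magnitude of the data.\footnote{We use $\tilde O(\cdot)$ to suppress factors polylogarithmic in $n$.} See \cite{JLSZ} for convex extensions. All these bounds depend on the numbers in the input.

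V\'egh~\cite{Vegh} gave the first strongly polynomial algorithm, which takes $O(n^3m^2)$ operations in the uncapacitated form. Olver and V\'egh~\cite{OV} reduced this to $O(mn(m+n\log n)\log(n^2/m))$, and to our knowledge this has remained the best bound. It is far from what is known for minimum cost flows, although the two problems are closely related~\cite{Truemper}. Orlin's algorithm~\cite{Orlin93} solves the uncapacitated minimum cost flow problem with $O(n\log n)$ shortest path computations, whereas the bound in \cite{OV} is $O(mn\log(n^2/m))$.

We close this gap up to logarithmic factors: $O(n\log^3 n)$ shortest path computations suffice. The resulting operation counts are as follows.
\begin{center}
\begin{tabular}{lll}
\hline
 & Uncapacitated & Capacitated\\
\hline
V\'egh~\cite{Vegh} & $O(n^3m^2)$ & $O(m^5)$\\
Olver and V\'egh~\cite{OV} & $O(mn(m+n\log n)\log(n^2/m))$ & $O(m^2(m+n\log n)\log m)$\\
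This paper & $O(n(m+n\log n)\log^3 n)$ & $O(m^2\log^4 m)$\\
\hline
Minimum cost flow~\cite{Orlin93} & $O(n(m+n\log n)\log n)$ & $O(m(m+n\log n)\log n)$\\
\hline
\end{tabular}
\end{center}
On dense uncapacitated instances, for example, the bound drops from $O(n^5)$ to $O(n^3\log^3 n)$.

Our algorithm is combinatorial. As in \cite{Tardos,Orlin93,Vegh,OV}, it progresses by finding dual constraints that are tight at an optimum. From Orlin~\cite{Orlin93} we take the plan of charging the work to the logarithmic growth of node demands relative to the unit of augmentation. From Olver and V\'egh~\cite{OV} we take unit augmentations on a flow with acyclic support, and the tolerance of temporary infeasibility. The difficulty in combining the two is that different nodes are rescaled at different rates, which destroys the integrality on which Orlin's analysis depends. Section~\ref{sec:overview} explains how we deal with this.

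\paragraph{The context of strongly polynomial Linear Programming.}
An algorithm is strongly polynomial if its number of arithmetic operations and comparisons is polynomial in the dimension of the input, and all intermediate numbers have polynomial encoding length. Linear programs with two nonzero entries per column are an important class for which such algorithms exist. Megiddo~\cite{Megiddo} solved dual feasibility, and primal feasibility reduces to generalized flow maximization~\cite{Vegh}. Dadush, Koh, Natura, Olver, and V\'egh~\cite{DKNOV,DKNOV2} solved the optimization problem by an interior point method. Their result is more general, but does not yield a faster algorithm for flow maximization. Even for ordinary maximum flow, it is a longstanding problem to improve polynomially on the strongly polynomial bound $O(mn)$~\cite{Orlin13,DOSV}.

\medskip
Section~\ref{sec:prelim} states the main theorem and proves three basic lemmas. Section~\ref{sec:alg} presents the algorithm and Section~\ref{sec:analysis} analyzes it, both under an assumption on the network that is removed in Section~\ref{sec:general}. Section~\ref{sec:conclusion} discusses the remaining gap to minimum cost flows.

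\section{Problem and preliminaries}\label{sec:prelim}
We write $z^+=\max\{z,0\}$, and use $\wedge$ and $\vee$ for the coordinatewise minimum and maximum. An instance consists of a weakly connected directed graph $(V,E)$ with $n\ge2$ nodes and $m$ arcs, a sink $t\in V$, positive gains $\gamma\in\R^E$, and demands $b\in\R^V$ with $b_t=0$. Parallel arcs are allowed. The net flow of $f\in\R^E$ at $i$ is $\nabla f_i=\sum_{ji\in E}\gamma_{ji}f_{ji}-\sum_{ij\in E}f_{ij}$. The problem and its dual are
\begin{align}
\max\ \nabla f_t\quad&\text{s.t.}\quad \nabla f_i\ge b_i\ \ \forall i\ne t,\qquad f\ge0,\tag{P}\label{P}\\
\min\ -\sum_{i\in V} b_ip_i\quad&\text{s.t.}\quad \gamma_{ij}p_j\le p_i\ \ \forall ij\in E,\qquad p_t=1,\qquad p\ge0.\tag{D}\label{D}
\end{align}

\begin{theorem}\label{thm:main}
There is a deterministic strongly polynomial algorithm that either finds optimal solutions to \eqref{P} and \eqref{D}, or correctly reports that \eqref{P} is infeasible or that it is unbounded. It performs $O(n(m+n\log n)\log^3 n)$ arithmetic operations and comparisons.
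\end{theorem}
An instance with arc capacities reduces to \eqref{P} on $n+m$ nodes and $2m$ arcs \cite[Section 8]{Vegh}. It is therefore solved in $O(m^2\log^4 m)$ operations.

The gain of a path or cycle is the product of the gains of its arcs. A cycle is \emph{flow generating} if its gain exceeds $1$. Until Section~\ref{sec:general} we assume the following.
\begin{center}
$(\star)$\quad The graph is strongly connected and has no flow generating cycle.
\end{center}

\paragraph{Prices.}
A \emph{price vector} is a positive $p\in\R^V$ with $\gamma_{ij}p_j\le p_i$ for all $ij\in E$. An arc is \emph{tight} if equality holds. Prices are the inverses of the labels in \cite{GPT,OV}. We do not require $p_t=1$, and we write $D(p)=-\sum_i b_ip_i/p_t$. Price vectors are closed under $\wedge$, $\vee$, and positive scaling. If $p_t=q_t$, then
\begin{equation}\label{eq:modular}
D(p\wedge q)+D(p\vee q)=D(p)+D(q).
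\end{equation}
Let $\Gamma(i,j)$ be the highest gain of an $i$-$j$ path, with $\Gamma(i,i)=1$. For each node $u$, both $\Gamma(\cdot,u)$ and $1/\Gamma(u,\cdot)$ are price vectors, and every price vector satisfies
\begin{equation}\label{eq:range}
\Gamma(i,u)\,p_u\le p_i\le p_u/\Gamma(u,i).
\end{equation}
The same inequalities show that the feasible region of \eqref{D} is a nonempty polytope of positive vectors. By \eqref{eq:modular}, its optimal face is closed under $\wedge$. Hence there is a coordinatewise \emph{least optimal solution} $p^*$. It is a vertex, and so has polynomial encoding length.

\paragraph{Plans.}
We measure flow by its value at the current prices, as is customary for market equilibria~\cite{DPSV}. We also record only the endpoints of the paths along which it travels. An ordered pair $(i,j)$ of distinct nodes is \emph{tight} if $\Gamma(i,j)p_j=p_i$, that is, if there is an $i$-$j$ path of tight arcs.

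\begin{definition}
A \emph{plan} is a nonnegative vector $x$ indexed by ordered pairs of distinct nodes. The pairs with $x_{ij}>0$ are its \emph{links}. The plan \emph{fits} the price vector $p$ if all its links are tight. We set $\partial x_i=\sum_j x_{ji}-\sum_j x_{ij}$, and call $w_i=\partial x_i-p_ib_i$ the \emph{excess} of $i\ne t$.
\end{definition}

We often use the following two facts. For any $h\in\R^V$ and any price vectors $p,q$,
\begin{gather}
\sum_i h_i\,\partial x_i=\sum_{i,j}x_{ij}(h_j-h_i),\label{eq:parts}\\
q_j/p_j\le q_i/p_i\quad\text{whenever $(i,j)$ is tight for $p$.}\label{eq:mono}
\end{gather}
If $q_i=(\lambda_i+h_i)p_i$ and $q'_i=\lambda_ip_i$, with $\lambda_t=1$ and $h_t=0$, then \eqref{eq:parts} gives
\begin{equation}\label{eq:diff}
p_t\bigl(D(q)-D(q')\bigr)=\sum_{i\ne t}h_iw_i-\sum_{i,j}x_{ij}(h_j-h_i).
\end{equation}
Our first lemma is a monotonicity statement of the kind familiar from optimization on lattices~\cite{Topkis}.

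\begin{lemma}\label{lem:cap}
If $x$ fits $p$ and $w_i\ge0$ for all $i\ne t$, then $p^*\le p/p_t$.
\end{lemma}
\begin{proof}
Let $q=p_tp^*$ and $h_i=(q_i/p_i-1)^+$. By \eqref{eq:mono}, $h_j\le h_i$ on every link $(i,j)$. Thus \eqref{eq:diff} gives $D(p\vee q)\ge D(p)$, and \eqref{eq:modular} gives $D(p\wedge q)\le D(q)$. As $p^*$ is the least optimal solution, $q\le p$.
\end{proof}

The second lemma is our form of the abundant arc criterion of \cite{Orlin93,Vegh,OV}.

\begin{lemma}\label{lem:abundant}
Suppose that $x$ fits $p$ and $p^*\le p/p_t$. If $x_{uv}>\sum_{i\ne t}w_i^+$, then $p^*_v/p^*_u=p_v/p_u$.
\end{lemma}
\begin{proof}
Let $\lambda_i=p_tp_i^*/p_i\in(0,1]$. By \eqref{eq:mono}, $\delta=\lambda_u-\lambda_v$ is nonnegative. Suppose that it is positive, and set
\[
h(z)=\min\{\delta,(\lambda_u-z)^+\},\qquad h_i=h(\lambda_i),\qquad q_i=(\lambda_i+h_i)p_i.
\]
We check that $q$ is a price vector. Let $ij\in E$. If $\lambda_j\le\lambda_i$, the constraint follows from that for $p$, since $z+h(z)$ is nondecreasing. Otherwise it follows from that for $p^*$, since $(z+h(z))/z$ is nonincreasing.

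We have $h_t=0$ and $h_v-h_u=\delta$, and $h_j\ge h_i$ on every link $(i,j)$. Hence \eqref{eq:diff} yields $p_t(D(q)-D(p^*))\le\delta\bigl(\sum_{i\ne t}w_i^+-x_{uv}\bigr)<0$, a contradiction.
\end{proof}

\paragraph{The cost of using old prices.}
Suppose that we update a plan while still valuing the demands at old prices, and convert to the new prices only afterwards. The third lemma bounds the error. The bound involves neither the size of the plan nor the number of its links.

\begin{lemma}\label{lem:loss}
Let $\bar x$ fit $\bar p$ and let $x$ fit $p$, where $\lambda_i=p_i/\bar p_i\in[1,3/2]$ for all $i$. Set
\[
y_i=\partial x_i-\bar p_ib_i,\qquad M=\tfrac12\|\partial x-\partial\bar x\|_1,\qquad x'_{ij}=\lambda_ix_{ij}.
\]
Then $x'$ fits $p$, and its excesses at the prices $p$ are $w'_i=\lambda_iy_i-\ell_i$, where the \emph{losses} $\ell_i$ are nonnegative and sum to at most $M/2$.
\end{lemma}
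\begin{proof}
The plans $x$ and $x'$ have the same links, and the formula holds with $\ell_j=\sum_i(\lambda_j-\lambda_i)x_{ij}$. By \eqref{eq:mono}, $\lambda_j\ge\lambda_i$ on the links of $x$, and $\lambda_j\le\lambda_i$ on the links of $\bar x$. So $\ell\ge0$, and $\sum_j\lambda_j\partial\bar x_j\le0$ by \eqref{eq:parts}. Using \eqref{eq:parts} again,
\[
\sum_j\ell_j=\sum_j\lambda_j\partial x_j\le\sum_j\lambda_j(\partial x_j-\partial\bar x_j)=\sum_j(\lambda_j-1)(\partial x_j-\partial\bar x_j)\le M/2.
\]
The last two steps use that the entries of $\partial x-\partial\bar x$ sum to zero, so that its positive entries sum to $M$.
\end{proof}

\section{The generalized flow algorithm}\label{sec:alg}
\subsection{Technical overview}\label{sec:overview}
The algorithm solves \eqref{D}; a primal solution is computed only at the end. It works in phases, each of which multiplies $p_t$ by at least $3/2$ while keeping the total excess at $O(n\log n)$. Call $|b_i|p_i$ the \emph{value} of node $i$. Nodes of very small value can be ignored. A node of large polynomial value has a link to which Lemma~\ref{lem:abundant} applies. Between these extremes the values can double only $O(n\log n)$ times in total, and we charge all the work to these doublings. This requires three ideas.

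\begin{itemize}
\item \emph{Frozen units.} In \cite{OV}, the relabelled flow stays fixed when the labels change. Doubling a node's value may then take a number of augmentations proportional to that value. Scaling the flow with the prices avoids this, but makes it fractional after every price update. We instead work in \emph{rounds}. Within a round we value the demands at the initial prices and run a successive shortest path method for ordinary flows. We rescale the plan once, at the end. The losses are repaired in further rounds, and by Lemma~\ref{lem:loss} they halve each time.

\item \emph{Price caps.} Once no node has a deficit, Lemma~\ref{lem:cap} gives upper bounds on $p^*$. We add these to the instance as arcs leaving $t$. They restrict the next price changes to the range needed in Lemma~\ref{lem:loss}. They also allow any node to borrow a reserve of excess directly from the sink.

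\item \emph{A moving threshold.} A round moves excesses towards a threshold $\theta$. Fractional links cost $O(1)$ extra augmentations for each node that ends near $\theta$. With a fixed threshold, the same nodes could incur this cost in many phases while their prices hardly grow. We choose $\theta$ so that there are at least as many nodes well below it as near it. Raising the former pays for the latter in a convex potential. This is a ball growing argument, reminiscent of the density thresholds in list labelling~\cite{IKR}.
\end{itemize}

\subsection{The overall algorithm via contraction}
Let $K=100\lceil\log_2 n\rceil$. We maintain a price vector $p$, a set $T\ni t$ of \emph{terminals}, and a plan $x$ that fits $p$ and whose links join terminals. We write $T'=T\setminus\{t\}$. The links within $T'$ always form an orientation of a forest, so there are fewer than $3n$ links. Other nodes serve only for transit. Links thus play a role similar to that of the transitive arcs in \cite{Orlin13,DOSV}.

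For each $i\ne t$ we add to the instance a \emph{cap arc} $ti$, which is tight at the start of every phase. Algorithm~\ref{alg:main} gives the overall structure. The symbols $E$, $b$, $\Gamma$, and $w$ always refer to the current instance, plan, and prices.

\begin{algorithm}[ht]
\caption{\textsc{Optimal-Prices}}\label{alg:main}
\begin{algorithmic}[1]
\Require An instance satisfying $(\star)$.
\Ensure An optimal solution to \eqref{D}.
\State $p\gets1/\Gamma(t,\cdot)$; if $b\ne0$, scale $p$ so that $\max_i|b_i|p_i=1/(2n)$.
\State $T\gets\{t\}$; $x\gets0$; add a cap arc $ti$ of gain $p_t/p_i$ for each $i\ne t$.
\While{$b\ne0$}
 \State Add to $T$ every node with $|b_i|p_i\ge1/(2n)$.\label{ln:activate}
 \State Choose a good threshold $\theta$.\label{ln:theta}\Comment{\emph{The phase starts here}}
 \State $x_{ti}\gets x_{ti}+(\theta-w_i)^+$ for each $i\in T'$.\label{ln:loan}
 \State \Call{Balance}{$\theta$, push}; $r\gets0$.
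 \While{$w_i<1$ for some $i\in T'$}
  \State $r\gets r+1$; \Call{Balance}{$\theta-5r$, pull}.
 \EndWhile
 \State \textsc{Truncate}; \textsc{Lift}.
 \State Reset the gain of each cap arc $ti$ to $p_t/p_i$.\label{ln:cap}
 \While{some link has $x_{ij}>10Kn$}
  \State Contract this link.
 \EndWhile
\EndWhile
\State \Return $p/p_t$.
\end{algorithmic}
\end{algorithm}

\paragraph{Good thresholds.}
A threshold $\theta=K+8k$, with $k\in\{0,\dots,\lceil\log_2n\rceil\}$, partitions $T'$ into
\[
T^-=\{i:w_i<\theta-4\},\qquad T^0=\{i:\theta-4\le w_i<\theta+4\},\qquad T^+=\{i:w_i\ge\theta+4\}.
\]
It is \emph{good} if $|T^0|\le|T^-|$. If it is not, then passing to $\theta+8$ increases $|T^-|$ to at least $2|T^-|+1$. As $|T'|<n$, a good threshold exists. Note that $K\le\theta\le2K-2$.

\paragraph{Contraction.}
To contract a link, name its ends $u$ and $v$ so that $v\ne t$. Add to $E$ two tight \emph{contraction arcs} $uv$ and $vu$, of gains $p_u/p_v$ and $p_v/p_u$. If $u\ne t$, add $b_vp_v/p_u$ to $b_u$. Set $b_v=0$ and remove $v$ from $T$. Replace $v$ by $u$ in all links, discarding loops and adding up parallel links. If $u\ne t$, the new excess of $u$ is $w_u+w_v$.

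The two demands may nearly cancel. If $u\ne t$ and now $|b_u|p_u<1/(2n)$, we also \emph{release} $u$. We will see that $\partial x_u>0$ at this point. While $u$ has an outgoing link $(u,j)$, take an incoming link $(i,u)$, subtract the smaller of the two amounts from both, and add it to $x_{ij}$ (or discard it if $i=j=t$). Then delete the remaining incoming links and remove $u$ from $T$.

The node $v$ has zero demand from now on, and never returns to $T$. Hence there are at most $n-1$ contractions, and line~\ref{ln:activate} adds a node at most $2n$ times in total.

\subsection{Balancing the excesses}
A call to \textsc{Balance} (Algorithm~\ref{alg:balance}) is a \emph{round}. Let $\bar p$ denote the prices at its start, and let $y_i=\partial x_i-\bar p_ib_i$. Thus $y$ starts out equal to $w$, and follows changes to the plan but not to the prices.

A node $i\in T'$ is a \emph{source} if $y_i\ge\theta+1$, and a \emph{target} if $y_i\le\theta-1$. The sink is a target in a push round and a source in a pull round. A link $(i,j)$ is \emph{thin} if $x_{ij}<1$, $i$ is not a source, and $j$ is not a target.

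The residual arc set $E_x$ consists of $E$ and, for each link $(i,j)$, a reverse arc $ji$ of gain $1/\Gamma(i,j)=p_j/p_i$. The price vectors of $(V,E_x)$ are exactly the price vectors that $x$ fits. We write $\Gamma_x$ for highest gains in $E_x$.

\begin{algorithm}[ht]
\caption{\textsc{Balance}$(\theta,\text{mode})$}\label{alg:balance}
\begin{algorithmic}[1]
\State $\bar p\gets p$.
\Loop
 \State While there is a thin link $(i,j)$, set $x_{ij}\gets0$.\label{ln:thin}
 \State \textbf{if} there is no target \textbf{then} exit the loop.
 \State Let $u$ be $t$ in a push round, and any target in a pull round.
 \State $\alpha\gets\min\{p_s/\Gamma_x(s,u):s\text{ is a source}\}$, with $\min\emptyset=\infty$.\label{ln:alpha}
 \State \textbf{if} mode $=$ push \textbf{then} $\alpha\gets\min\{\alpha,\frac32\bar p_t\}$.
 \State $p\gets p\vee\alpha\Gamma_x(\cdot,u)$.\label{ln:price}
 \State \textbf{if} mode $=$ push and $p_t=\frac32\bar p_t$ \textbf{then} exit the loop.
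 \State Augment one unit from a source to a target.\label{ln:aug}
\EndLoop
\State $x_{ij}\gets x_{ij}\,p_i/\bar p_i$ for every link $(i,j)$.\label{ln:rescale}
\end{algorithmic}
\end{algorithm}

It remains to specify line~\ref{ln:aug}. A \emph{route} is a sequence of distinct terminals such that, whenever $j$ follows $i$, the pair $(i,j)$ is tight or $(j,i)$ is a link. Let $s$ attain the minimum in line~\ref{ln:alpha}. After the price update, a highest gain $s$-$u$ path in $E_x$ is tight, so the terminals on it form a route.

Scan this route from $s$. On entering a tree of the forest on $T'$, replace the part between the first and the last visit to that tree by the path in the tree. Then pass to a minimal subroute that begins at a source and ends at a target. For each step from $i$ to $j$ on this subroute, decrease $x_{ji}$ by $1$ if $(j,i)$ is a link, and increase $x_{ij}$ by $1$ otherwise.

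\subsection{Adjusting the prices}
The subroutine \textsc{Truncate} serves only to control encoding lengths, and adapts the anchors of \cite{OV}. Let $\varepsilon=1/(nK^4)$. For $u\in T'$, let $\tilde p_u$ be the largest number not exceeding $p_u$ for which $|b_u|\tilde p_u$ is an integer multiple of $\varepsilon/(2n)$. Let $\tilde p_t=p_t$. Set
\[
p_i\gets\max_{u\in T}\Gamma_x(i,u)\,\tilde p_u\qquad\text{for all }i\in V.
\]
This is a price vector of $E_x$, so the two ends of a link are scaled by the same factor. Scale the amount on the link by this factor too. By \eqref{eq:range} applied to $E_x$, no price increases, and each terminal $u$ keeps a price of at least $\tilde p_u$. Thus $p_t$ is unchanged. The price and the excess of each $u\in T'$ are multiplied by a common factor in $[1-\varepsilon,1]$, and its value stays at least $1/(2n)$.

The subroutine \textsc{Lift} raises the prices of the nonterminals as far as possible. It also skips phases in which nothing would happen. Define
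\[
a_i=\min_{u\in T'}p_u/\Gamma(u,i),\qquad p^\beta_i=\min\{a_i,\ \beta/\Gamma(t,i)\}\quad\text{for finite }\beta\in[p_t,a_t].
\]
Each $p^\beta$ is a price vector that agrees with $p$ on $T'$ and has $p^\beta_t=\beta$. If some link is incident to $t$, take $\beta=p_t$. Otherwise take the least $\beta\ge p_t$ such that $\beta=a_t$, or $|b_i|p^\beta_i\ge1/(2n)$ for some $i\notin T$. This $\beta$ is finite because $b\ne0$. Set $p\gets p^\beta$. The plan still fits $p$, and for every $i\notin T$ there is a terminal $u$ with $(u,i)$ tight.

\section{Analysis}\label{sec:analysis}
This section establishes the following.
\begin{theorem}\label{thm:alg}
Algorithm~\ref{alg:main} is strongly polynomial, and returns an optimal solution to \eqref{D} after $O(n(m+n\log n)\log^3n)$ operations.
\end{theorem}
Section~\ref{sec:correct} shows that each phase ends and that the output is correct. Section~\ref{sec:count} counts the phases and augmentations. Section~\ref{sec:work} treats the implementation and the encoding lengths.

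\subsection{Correctness}\label{sec:correct}
From now on $p^*$ denotes the least optimal solution of the input instance. We show that the following statements hold at the start of every phase, that is, in line~\ref{ln:theta} of Algorithm~\ref{alg:main}.
\medskip
\begin{compactenum}[({I}1)]
\item The current feasible region of \eqref{D} contains $p^*$. On this region, the current and the original objective differ by a constant.
\item The plan fits $p$, its links join terminals, and the links within $T'$ form an orientation of a forest.
\item The cap arcs are tight, and no link carries more than $10Kn$.
\item $T'$ is the set of nodes of value at least $1/(2n)$, and $w_i\ge-1$ for all $i\in T'$.
\item $X:=\sum_{i\in T'}(w_i-3K)^+$ is at most $6K+1$ times the number of contractions so far.
\end{compactenum}
\medskip
They hold in the first phase. Since no input arc is ever removed, (I1) implies that the current instance satisfies $(\star)$ and has $p^*$ as its least optimal solution. Whenever (I5) holds and the nonterminals have value at most $1$, we have
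\begin{equation}\label{eq:excess}
\sum_{i\ne t}w_i^+\le X+3K(n-1)<10Kn.
\end{equation}
In particular, $|b_i|p_i\le|\partial x_i|+|w_i|\le10Kn^2$ at the start of a phase.

Consider a phase that starts with (I1)--(I5) and with prices $p^0$. In the next lemma, $w$ and $w'$ are the excesses before and after a round, and $\lambda=p/\bar p$ is taken at its end. The vector $y$ and the \emph{movement} $M$ are as in Lemma~\ref{lem:loss}, taken just before the rescaling in line~\ref{ln:rescale} of Algorithm~\ref{alg:balance}.

\begin{lemma}\label{lem:round}
A round with threshold $\theta\in[2,2K-2]$ terminates and preserves (I2). With $J=\{i\in T':y_i\le\theta+2\}$, the following hold.
\begin{compactenum}[(i)]
\item The round performs at most $M+2|J|$ augmentations.
\item $\theta-2\le y_i\le\max\{w_i,\theta+2\}$ for all $i\in T'$.
\item $\bar p\le p\le\frac32p^0$, and $w'_i\ge\theta-2-\ell_i$ for all $i\in T'$, where $\ell\ge0$ and $\sum_i\ell_i\le M/2$.
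\item $w'_i\le y_i+2K(\lambda_i-1)$ and $w'_i\le\max\{w_i,3K\}$ for all $i\in T'$.
\end{compactenum}
\end{lemma}
\begin{proof}
Line~\ref{ln:price} takes the maximum of two price vectors of $E_x$, so the plan still fits. It sets $p_u=\alpha$ and does not change the price of any source.

Suppose that an augmentation decreases $x_{ji}$ on a step from $i$ to $j$. By minimality of the subroute, $j$ is not a source and $i$ is not a target. No link is thin, so $x_{ji}\ge1$, and $x$ stays nonnegative. New links are tight. The route meets each tree in at most one stretch, which is a path of that tree, so no cycle is created in $T'$. Thus (I2) is preserved.

For $i\in T'$, an augmentation or deletion changes $y_i$ by at most $1$. It can increase $y_i$ only if $y_i<\theta+1$, and decrease it only if $y_i>\theta-1$. So $y_i$ stays between $\min\{w_i,\theta-2\}$ and $\max\{w_i,\theta+2\}$. Moreover, once $i$ is not a source, $y_i\le\theta+2$ holds for the rest of the round.

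(i) Let $\Psi=\sum_{i\in T'}|y_i-\theta|\pm\partial x_t$, with the plus sign in a pull round and the minus sign in a push round. It is bounded, by the preceding paragraph and because $\partial x$ sums to zero. Each augmentation decreases $\Psi$ by $2$. An integral entry of $x$ stays integral until line~\ref{ln:rescale}. Hence only links present at the start are deleted as thin, each at most once, and the round terminates.

Deleting a link $(i,j)$ of amount $\delta<1$ changes two terms of $\Psi$, each by at most $\delta$. If $j$ is a source, its term decreases by $\delta$, so $\Psi$ does not increase. Otherwise $j\ne t$, since $j$ is not a target either; thus $j\in J$ and $i\in J\cup\{t\}$. By (I2), at most $2|J|$ initial links are of this kind, and their deletions increase $\Psi$ by at most $4|J|$ in total. The net decrease of $\Psi$ over the round is at most $2M$. This proves (i).

(ii) Only the lower bound remains. A push round starts with $w_i\ge\theta$, and a pull round ends without targets.

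(iii) Prices do not decrease in a round. The push round raises $p_t$ to $\frac32p_t^0$, and pull rounds leave it unchanged. The cap arcs then give $p\le\frac32p^0\le\frac32\bar p$. So Lemma~\ref{lem:loss} applies, and $\lambda_iy_i\ge y_i\ge\theta-2\ge0$.

(iv) We have $w_i'\le\lambda_iy_i$. If $\lambda_i=1$, both claims follow from (ii). If $\lambda_i>1$, then $i$ was not a source at some time, so $y_i\le\theta+2\le2K$, and both claims follow again.
\end{proof}

The sink can only be an end of an augmenting route. Together with the definition of thin links, this shows that before the rescaling,
\begin{equation}\label{eq:sink}
\begin{array}{l}
\text{in a push round, no $x_{ti}$ increases and no $x_{it}$ decreases;}\\
\text{in a pull round, no $x_{ti}$ decreases and no $x_{it}$ increases.}
\end{array}
\end{equation}

\begin{lemma}\label{lem:pull}
Let $M$ be the movement of the push round. The phase has at most $M$ pull rounds, all with threshold at least $4$. Together they perform at most $5M$ augmentations.
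\end{lemma}
\begin{proof}
Line~\ref{ln:loan} of Algorithm~\ref{alg:main} does not change $X$, so \eqref{eq:excess} holds when the push round starts. By \eqref{eq:sink}, $M$ is the total decrease of $y$ on $T'$. As $y$ ends nonnegative, $M<10Kn$. Let $R=\lceil\log_2(10Kn)\rceil$ and $\theta_r=\theta-5r$. Since $R\le2\lceil\log_2n\rceil+10$, we have $\theta_r\ge K-5R\ge4$ for all $r\le R$.

Number the push round $0$, and let $\Lambda_r$ be the total loss of round $r$. Then $\Lambda_0\le M/2$. Consider round $r+1\le R$, with movement $M'$, and let $\ell$ be the losses of round $r$. By Lemma~\ref{lem:round}(iii), it starts with
\[
w_i\ge\theta_{r+1}+3-\ell_i\qquad\text{for all }i\in T'.
\]
If $y_i>w_i$ at its end, then $y_i\le\theta_{r+1}+2$, and so $y_i-w_i\le\ell_i$. By \eqref{eq:sink}, $\partial x_t$ does not increase. Therefore $M'\le\Lambda_r$ and $\Lambda_{r+1}\le\Lambda_r/2$. Every $i\in J$ satisfies $\ell_i+(w_i-y_i)^+\ge1$, so $|J|\le\Lambda_r+M'\le2\Lambda_r$. The round thus performs at most $5\Lambda_r\le5M/2^{r+1}$ augmentations.

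After round $r\le R$, all excesses on $T'$ are at least $2-\Lambda_r$. Round $r+1$ is therefore executed only if $\Lambda_r>1$, which requires $2^{r+1}<M$. So there are at most $\min\{R,M\}$ pull rounds, and the claims follow.
\end{proof}

\begin{lemma}\label{lem:invariants}
Statements (I1)--(I5) hold at the start of every phase. If Algorithm~\ref{alg:main} terminates, its output is optimal for the input instance.
\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:round} and~\ref{lem:pull}, the rounds of a phase preserve (I2), do not increase $X$, and end with $w_i\ge1$ on $T'$. After \textsc{Truncate} and \textsc{Lift}, (I2) and (I5) still hold, and $w_i\ge1-\varepsilon\ge3/4$ on $T'$.

At this point every nonterminal has value at most $3/(4n)$. If \textsc{Lift} did not change $p_t$, this follows from (I4) and the cap arcs. Otherwise the minimality of $\beta$ gives the bound $1/(2n)$. For the sake of the argument, extend the plan by sending $p_ib_i$ to each nonterminal $i$ with $b_i>0$, along a tight pair from a terminal. At most $3/4$ is sent in total, so all excesses of the extended plan are nonnegative. By Lemma~\ref{lem:cap}, $p^*\le p/p_t$. Hence $p^*$ satisfies the new cap constraints in line~\ref{ln:cap}. These imply the old ones, because $p$ satisfies the old ones. So (I1) is preserved.

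Now consider a contraction. By \eqref{eq:excess} and Lemma~\ref{lem:abundant}, $p^*$ satisfies the constraints of both contraction arcs. These fix the ratio of the prices of $u$ and $v$, so moving $b_v$ changes the objective only by a constant. This gives (I1). The renamed links are tight through the contraction arcs. The forest on $T'$ has an edge contracted or a node deleted, so (I2) holds. The excesses on $T'$ remain at least $3/4$, and $X$ grows by at most $3K$.

If $u$ is released, then $|b_u|p_u<1/4$, so $0<\partial x_u\le w_u+1$. The new links are tight, being concatenations of tight pairs. Each pairing exhausts one of its two links, so the pairings form an acyclic graph on the links at $u$. The neighbours of $u$ in $T'$ lie in distinct trees once $u$ is removed. Hence (I2) is preserved. The other excesses do not decrease, and they grow by at most $w_u+1$ in total, while the term $(w_u-3K)^+$ leaves $X$. So $X$ grows by at most $3K+1$, and (I5) follows.

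Statement (I3) holds by construction. So does (I4), since a node added in line~\ref{ln:activate} has $|w_i|=|b_i|p_i\le1$. At termination $b=0$, so by (I1) the original objective is constant on the current feasible region. This region contains both $p^*$ and $p/p_t$.
\end{proof}

\subsection{Bounding the number of augmentations}\label{sec:count}
We use the potential $\Phi=\sum_{i\in T'}\varphi(w_i)$, where
\[
\varphi(z)=\begin{cases}0&\text{if }z\le0,\\ z^2/2&\text{if }0\le z\le3K,\\ 3Kz-9K^2/2&\text{if }z\ge3K.\end{cases}
\]
The function $\varphi$ is convex, nondecreasing, and $3K$-Lipschitz. Let $\kappa_i\in[1,3/2]$ be the factor by which all the rounds of a phase together multiply $p_i$. The \emph{growth} of the phase is $g=\sum_{i\in T'}(\kappa_i-1)$.

\begin{lemma}\label{lem:phase}
Let $\Phi$ and $\Phi'$ be the potentials at the start of a phase and after its last round. The number of augmentations plus the number of pull rounds in the phase is at most $15(\Phi-\Phi'+14K^2g)$.
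\end{lemma}
\begin{proof}
Let $w$ be the excesses at the start of the phase, before line~\ref{ln:loan}. Let $y$, $M$, and $J$ refer to the push round. Set
\[
W=\sum_{i\in T^-}(\theta-w_i)+H,\qquad\text{where}\quad H=\sum_{i\in T^+}(w_i-y_i).
\]
All terms are nonnegative, and $W\ge4|T^-|+H$. Recall that $|T^0|\le|T^-|$.

\emph{The work is at most $15W$.} By \eqref{eq:sink} and Lemma~\ref{lem:round}(ii),
\[
M=\sum_{i\in T'}\bigl(\max\{w_i,\theta\}-y_i\bigr)^+\le2|T^-|+6|T^0|+H\le2W.
\]
A node of $J\cap T^+$ contributes at least $2$ to $H$, so $|J|\le2|T^-|+H/2\le W/2$. The push round therefore has at most $3W$ augmentations. By Lemma~\ref{lem:pull}, there are at most $2W$ pull rounds, with at most $10W$ augmentations.

\emph{The push round pays for $W$.} Let $\psi(z)=\varphi(z)-\varphi(\theta)-\theta(z-\theta)$. This function is convex, and equals $(z-\theta)^2/2$ on $[\theta-4,\theta+4]$. We apply Lemma~\ref{lem:round}(ii) to each of the three classes.
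\begin{itemize}
\item For $i\in T^-$, we have $\psi(w_i)\ge2(\theta-w_i)\ge\theta-w_i+4$ and $\psi(y_i)\le2$.
\item For $i\in T^0$, we have $\psi(y_i)\le\max\{2,\psi(w_i)\}\le\psi(w_i)+2$.
\item For $i\in T^+$, we have $\psi(w_i)-\psi(y_i)\ge w_i-y_i$. Indeed, $y_i\ge\theta-2$ and $w_i\ge\theta+4$, and the chord of $\psi$ from $\theta-2$ to $\theta+4$ has slope $1$.
\end{itemize}
Summing these and using $|T^0|\le|T^-|$ gives
\begin{equation}\label{eq:drop}
\Phi-\sum_{i\in T'}\varphi(y_i)\ge W+\theta\sum_{i\in T'}(w_i-y_i).
\end{equation}
The last sum is the change in $\partial x_t$ caused by line~\ref{ln:loan} and the push round, before rescaling. By \eqref{eq:sink}, only links $(t,i)$ that survive the round can contribute negatively. Each contributes at least $-(\theta-w_i)^+\ge-2K$. Such a link is tight at the end of the round, and the cap arc $ti$ was tight at its start. Hence $\kappa_i=3/2$, and there are at most $2g$ such links. The right hand side of \eqref{eq:drop} is thus at least $W-8K^2g$.

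\emph{The rest of the phase costs at most $6K^2g$.} We claim that after each round, the excess of $i\in T'$ is at most $y_i+2K(\kappa-1)$, where $\kappa$ is the factor by which $p_i$ has grown in the phase so far. For the push round this is Lemma~\ref{lem:round}(iv). A pull round has a threshold $\theta'$ with $\theta'+2\le\theta-3<y_i$. By Lemma~\ref{lem:round}(ii) and (iv), it therefore ends with an excess of at most
\[
y_i+2K(\kappa-1)+2K(\lambda_i-1)\le y_i+2K(\kappa\lambda_i-1).
\]
This proves the claim. As $\varphi$ is nondecreasing and $3K$-Lipschitz, $\Phi'\le\sum_{i\in T'}\varphi(y_i)+6K^2g$. Altogether, $W\le\Phi-\Phi'+14K^2g$.
\end{proof}

\begin{theorem}\label{thm:count}
Algorithm~\ref{alg:main} performs $O(n\log^3n)$ phases, rounds, and augmentations.
\end{theorem}
\begin{proof}
Consider the first $N$ phases, for any finite $N$. Let $A$ be their total number of augmentations and pull rounds, and let $G$ be their total growth. We derive three inequalities.

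First, $\Phi\le n$ at the start of the first phase, and \textsc{Truncate} and \textsc{Lift} do not increase $\Phi$. Adding a terminal increases it by at most $1$. For $z\ge0$ we have $3Kz-9K^2/2\le\varphi(z)\le3Kz$. So merging two excesses increases $\Phi$ by at most $9K^2$, and releasing $u$ increases it by at most $3K(w_u+1)-\varphi(w_u)=O(K^2)$. Since $\Phi\ge0$, Lemma~\ref{lem:phase} sums to
\begin{equation}\label{eq:A}
A\le O(nK^2)+210K^2G.
\end{equation}

Second, split the time that each node spends in $T'$ into intervals, at the contractions in which it takes part. There are at most $3n$ intervals in all. Within an interval the node's demand is constant. Its value starts at $1/(2n)$ or more, and is at most $15Kn^2$ after the rounds of any phase. Each phase multiplies the value by at least $(1-\varepsilon)\kappa_i$. Since $\kappa_i-1\le\log_2\kappa_i$ and $-\log_2(1-\varepsilon)\le2\varepsilon$, we get
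\begin{equation}\label{eq:G}
G\le3n\log_2(30Kn^3)+2\varepsilon nN=O(nK)+2N/K^4.
\end{equation}

Third, call a phase \emph{busy} if it contains an augmentation, or if its push round multiplies the price of some node of $T'$ by $3/2$. At most $A+2G$ of the $N$ phases are busy. Consider a phase that is not. No link at $t$ survives its push round: such a link would be tight both before and after the round, and its other end would have risen by $3/2$. The pull rounds create no links, so \textsc{Lift} uses its second rule for $\beta$.

Consequently, either a nonterminal is about to enter $T$, or $(u,t)$ is tight for some $u\in T'$. In the latter case, unless a contraction intervenes, the next push round multiplies $p_u$ by $3/2$, by \eqref{eq:mono}. So a phase that is not busy is followed by a new terminal, a contraction, or a busy phase. Hence
\begin{equation}\label{eq:N}
N\le2(A+2G)+O(n).
\end{equation}

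Combining \eqref{eq:A}--\eqref{eq:N} gives $N\le O(nK^3)+848N/K^2$. As $K\ge100$, we conclude that $N=O(nK^3)$, and in particular the algorithm terminates. Then $G=O(nK)$ and $A=O(nK^3)$.
\end{proof}

\subsection{Bounding the work per augmentation}\label{sec:work}
The initial prices are found by the multiplicative Bellman--Ford algorithm in $O(nm)$ operations. The graph $(V,E_x)$ always has $m+O(n)$ arcs, and its reduced gains $\gamma_{ij}p_j/p_i$ are at most $1$. Thus $\Gamma_x(\cdot,u)$ is computed by the multiplicative version of Dijkstra's algorithm in $O(m+n\log n)$ operations~\cite{FT}. A round needs at most one more such computation than it has augmentations.

\textsc{Truncate} and \textsc{Lift} need three more Dijkstra computations per phase, two of them with several starting nodes. Choosing $\theta$ takes $O(n\log n)$ operations. So does finding all the $\tilde p_u$ by binary search, since values are at most $15Kn^2$. An augmentation, a rescaling, and a contraction each take $O(n)$ operations.

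Line~\ref{ln:thin} of \textsc{Balance} also takes $O(n)$ operations, even though one deletion can make other links thin. Root the trees of the forest. Let each link be \emph{owned} by its child end, or by its end other than $t$. A node owns at most three links. Being thin imposes one condition on each end of a link of amount below $1$.

At each terminal, keep two lists, for the incoming and the outgoing links of amount below $1$ that are owned by the other end and satisfy the condition there. Also keep a list of those nonempty lists whose terminal satisfies the remaining condition. These structures are built in $O(n)$ time and provide a thin link in constant time. A deletion changes the status of at most two nodes, and so causes $O(1)$ updates.

With Theorem~\ref{thm:count}, this gives the operation count in Theorem~\ref{thm:alg}. The next lemma completes its proof.

\begin{lemma}
For rational input, all numbers computed by Algorithm~\ref{alg:main} have encoding length polynomial in that of the input.
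\end{lemma}
\begin{proof}
Call a number \emph{short} if its length is bounded by a polynomial in the input length that does not depend on the phase. The gain of a contraction arc is a ratio of two entries of $p^*$. A nonzero current demand $b_i$ is a sum of input demands $b_j$ multiplied by $p_j^*/p_i^*$. These numbers are therefore short, and so is $\tilde p_u$ for $u\in T'$.

A simple path in $E$ contains at most one cap arc. Its gain is thus a short multiple of some $\chi\in\mathcal C$, where $\mathcal C$ consists of $1$ and the current gains of the cap arcs. A link $(i,j)$ with $i\ne t$ has a tight path without cap arcs. Indeed, an augmentation creates it from a path with no internal terminal, and contractions and releases preserve the property. So the reverse arc of such a link has a short gain.

After \textsc{Truncate}, each $i\in T'$ has a simple tight path in $E_x$ to a terminal $u$ of price $\tilde p_u$. If the path meets $t$, we end it there. It then contains no cap arc, and only its last arc can be the reverse of a link leaving $t$. Hence either $p_i$ is short, or the path ends at $t$ and $p_t/p_i$ is a short multiple of some $\chi\in\mathcal C$.

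Suppose that \textsc{Lift} changes $p_t$. Then there was no link at $t$ and no tight pair $(u,t)$ with $u\in T'$, so all prices on $T'$ are short. The new $p_t$ is $p_u/\Gamma(u,t)$ for some $u\in T'$, or $\Gamma(t,i)/(2n|b_i|)$ for some $i\notin T$. Either way, it is a short multiple of some $\chi\in\mathcal C$.

Whether or not $p_t$ changes, after \textsc{Lift} every nonterminal is reached from a terminal by a tight path containing no other terminal. It follows that every new cap gain $p_t/p_i$ is a short multiple of $p_t$ or of some $\chi\in\mathcal C$. So the largest length among $p_t$ and the cap gains grows only by an additive polynomial per phase. By Theorem~\ref{thm:count} it remains polynomial, and so do the lengths of all prices at the start of a phase.

During the rounds of a phase the instance is fixed, and all numbers $\Gamma_x(i,j)$ have polynomial length. A changed price equals $p_s\Gamma_x(i,u)/\Gamma_x(s,u)$ or $\frac32\bar p_t\Gamma_x(i,t)$. Each update thus adds only a polynomial to the largest length of a price.

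Finally, the entries of $x$ are polynomially bounded in magnitude. They change by adding or subtracting integers, other entries, or numbers $p_ib_i$, and by multiplication with ratios of prices. Each step therefore adds only a polynomial to the length of their common denominator.
\end{proof}

\section{General instances and primal solutions}\label{sec:general}
We now derive Theorem~\ref{thm:main} from Theorem~\ref{thm:alg}. One call to Algorithm~\ref{alg:main} suffices.

\paragraph{No flow generating cycles.}
Here the graph need not even be weakly connected. We use the standard device of auxiliary arcs with very small gain. Let $\rho$ be twice the maximum of $1$ and all the numbers $\gamma_e$ and $1/\gamma_e$. For every $i\ne t$, add auxiliary arcs $ti$ and $it$ of gain $\rho^{-n}$. The extended instance satisfies $(\star)$. Let $p$ be the optimal dual solution returned by Algorithm~\ref{alg:main}.

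Since $p$ is positive, the optimal flows $f$ of the extended instance are those that use only tight arcs and meet all demands with equality. Equivalently, the numbers $p_if_{ij}$ form an ordinary flow on the tight arcs with net inflow $p_ib_i$ at each $i\ne t$. One maximum flow computation finds such an $f$ in $O(n(m+n)\log n)$ operations~\cite{ST}.

Suppose that $f$ uses an auxiliary arc $ti$. Then $p_i=\rho^n$, while $p_t=1$. Sorting the prices yields a set $Y$ with $i\in Y$ and $t\notin Y$, such that every price in $Y$ is at least $\rho$ times every price outside. By the choice of $\rho$, no input arc enters $Y$, and no arc leaving $Y$ is tight. Thus
\[
\sum_{j\in Y}p_jb_j=\sum_{j\in Y}p_j\nabla f_j>0.
\]
On the other hand, every nonnegative flow $f'$ on the input arcs has $\sum_{j\in Y}p_j\nabla f'_j\le0$. So \eqref{P} is infeasible.

Otherwise, the restriction of $f$ to the input arcs is feasible. Its demand constraints can be slack only at nodes whose auxiliary arc to $t$ was used, and these have price $\rho^{-n}$. If there are no such nodes, the restriction and $p$ are optimal. If there are, they lie in a set $Z\not\ni t$ such that every price outside $Z$ is at least $\rho$ times every price in $Z$. No input arc leaves $Z$, and no input arc entering $Z$ is tight. Setting the prices on $Z$ to zero gives a feasible solution to \eqref{D} that is complementary to the restriction of $f$. Both are therefore optimal.

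\paragraph{The general case.}
Following \cite{OV}, call a node \emph{flooded} if it is reachable from a flow generating cycle, and let $F$ be the set of these nodes. Run the Bellman--Ford algorithm separately in each strongly connected component, to find one such cycle if there is any. A graph search from the cycles found identifies $F$. This takes $O(nm)$ operations in total.

Each demand in $F$ can be met inside $F$, by generating flow on one of these cycles and sending it along a path. This takes $O(n^2)$ operations in all. No arc leaves $F$, so \eqref{P} is feasible exactly if the demands in $V\setminus F$ can be met inside $V\setminus F$.

If $t\notin F$, solve the instance on $V\setminus F$ as above. If it is feasible, extend its optimal solutions by the flow just described and by zero prices on $F$. Complementary slackness continues to hold. If $t\in F$, then \eqref{P} is unbounded whenever it is feasible. Feasibility is decided on $V\setminus F$ together with a new isolated sink.

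All numbers in this section have polynomial encoding length, and the operation count is dominated by that of Algorithm~\ref{alg:main}. This proves Theorem~\ref{thm:main}.

\section{Conclusions and future research}\label{sec:conclusion}
The natural target for this problem is Orlin's bound $O(n(m+n\log n)\log n)$. Theorem~\ref{thm:main} falls short of it by a factor $\log^2n$. In our analysis this factor comes from the range of $\Theta(\log n)$ thresholds, which makes each doubling of a price cost $O(\log^2n)$ in the potential. We do not know whether it can be removed.

A polynomial improvement of our bound would carry over to minimum cost flows, by the classical connection between the two problems (cf.~\cite{Truemper}). To see this, take a strongly connected uncapacitated instance with integer costs $0\le c_e\le C$, where $C\ge1$, and integer demands $d$ summing to zero. Choose any sink $t$, let $b_i=d_i$ for $i\ne t$, and set
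\[
\gamma_e=\frac1{1+\delta c_e},\qquad\text{where}\quad\delta=\frac1{4nC^2(1+\|d\|_1)}.
\]
An optimal solution $p$ to \eqref{D} has $|p_i-1|\le2n\delta C$. Its tight arcs therefore carry an ordinary flow whose net inflows differ from $d$ by less than $1$ in the $\ell_1$-norm. By integrality, every node set without an entering tight arc has nonpositive total demand. So the tight arcs also carry a flow that meets $d$ exactly. Every residual cycle of this flow has gain at most $1$, and hence cost at least $-n\delta C^2>-1$. As the costs are integers, the flow is optimal. Minimum cost flow thus reduces to one instance of \eqref{P} and one maximum flow computation on the same graph.

It would also be interesting to obtain a comparable bound for minimum cost generalized flow, where strong polynomiality is known through interior point methods~\cite{DKNOV,DKNOV2}. The dual feasible region is still a lattice in that setting. However, flow valued at the dual prices is no longer conserved along tight arcs, so Lemma~\ref{lem:loss} would need a substitute.

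\end{document}
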